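\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Switching for arbitrary connection patterns]{A switching identity for arbitrary connection patterns in cable-graph loop soups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Werner's switching identity describes a critical cable-graph loop-soup conditioned to connect two points. We extend it to any finite number of points and any partition of these points into clusters. The conditioning amounts to adding one Brownian tree per cluster, subject to explicit avoidance conditions. We also determine exactly when a connection of finitely many points can be produced by adding something independent, as it can for two points. As an application, we obtain the asymptotics of all multi-point functions in $\Z^d$ for $d\ge7$, which proves a conjecture of Cai and Ding.
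\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Informal overview}
Consider the clusters of a critical Brownian loop-soup on a cable-graph, or equivalently the sign-clusters of the Gaussian free field (GFF). Werner \cite[Theorem 2]{W} showed that, given the occupation times at $x$ and $y$, one can realize the conditioning on $x\lr y$ by means of an odd number of independent excursions from $x$ to $y$. His version for more points \cite[Section 4.2]{W} concerns the event that each cluster contains an even number of marked points. It does not describe the conditioning on $x\lr y\lr z$, and it does not distinguish one cluster containing four points from two clusters containing two points each.

We give here an exact identity for every connection pattern. For three points, it goes as follows. Choose a point $w$ according to the length measure. Add to an unconditioned loop-soup a Brownian path from $z$ to $w$, and two Brownian paths that leave $w$ in opposite directions and end at $x$ and $y$. Keep the outcome if these last two paths are not joined, either directly or by loops that avoid $w$. The resulting occupation field is that of a loop-soup conditioned on $x\lr y\lr z$ and weighted by the square root of its local time at $z$. For more points, the tripod becomes a binary tree or a forest.

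One would like to do without the avoidance conditions, and simply add something independent. We will see that this is possible if and only if the graph is tree-like as seen from the marked points. In $\Z^d$, it is possible for two points and never for more.

\subsection*{Background}
Our cable-graphs $G$ are obtained from countable, locally finite graphs by turning the edges into segments. Some ends of edges may be boundary points. These do not belong to $G$, and Brownian motion is killed there. We assume that the Green's function $g$ of $-\Delta$ is finite, but not that $G$ is connected. Removing a point or the closure of a cluster then gives another such graph. A superscript indicates the graph when needed. We use the following standard facts, see \cite{LJ,L,LW,WP}.

\begin{itemize}
\item (Loop-soup and GFF). Brownian motion has generator $\Delta/2$, and $\ell_\gamma$ is the density of the occupation measure of a path $\gamma$ with respect to the length measure. Let $\cL$ be the critical loop-soup and $\Lambda$ its occupation field. The clusters of $\cL$ are the components of $\{\Lambda>0\}$, and $\cC(z)$ denotes the one containing $z$. Multiplying $\sqrt\Lambda$ by an independent fair sign on each cluster gives a GFF $\Gamma$ with covariance $g$. The loops that avoid a finite set $X$ form a loop-soup $\cL^X$ in $G\setminus X$, with occupation field $\Lambda^X$, independent of the other loops. We write $\cL^w$, $\Lambda^w$ and $G\setminus w$ when $X=\{w\}$.

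\item (Markov property). Let $U$ be a given point or connected open set, and let $\cC$ be the union of $U$ and the clusters that meet it. Given the loops in these clusters, the remaining loops form a loop-soup in $G\setminus\overline\cC$.

\item (Killing). For a finite measure $k\ge0$ with compact support, put $\langle k,f\rangle=\frac12\int f\,dk$. Let $P_k$ be the law of $\Gamma$ reweighted by $e^{-\langle k,\Gamma^2\rangle}$. It is the law of a GFF with covariance $g_k=(-\Delta+k)^{-1}$, and the signs of the clusters are still independent and fair given $\Gamma^2$.

For a finite set $J$, let $Q=Q(k)$ be the inverse of $(g_k(u,v))_{u,v\in J}$, and write $q_v=Q_{vv}$ and $c_{uv}=-Q_{uv}$. Then $c_{uv}$ is the Laplace transform $\int e^{-\langle k,\ell_\gamma\rangle}\nu(d\gamma)$ of the measure $\nu$ on excursions from $u$ to $v$ in $G\setminus J$. Similarly, $e^{-q_va^2/2}$ is, up to a factor independent of $k$, the Laplace transform of the Poisson process of excursions from $v$ to $v$ in $G\setminus J$, run for a local time $a^2$.

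\item (Lupu's formula). Suppose that the components of $G\setminus J$ that are adjacent to both $u$ and $v$ are adjacent to no other point of $J$. Under $P_k$ and given $\Gamma|_J$, the probability that $u$ and $v$ are joined through these components by a path on which $\Gamma>0$ is
\begin{equation}\label{lupu}
1-\exp\big(-2c_{uv}\,\Gamma(u)^+\Gamma(v)^+\big).
\end{equation}
In $\Z^d$ with $d\ge3$, the clusters are bounded and $P[x\lr y]\le C|x-y|^{2-d}$.
\end{itemize}

\subsection*{The switching property for trees}
We first define the objects that will be added to the loop-soup.

\emph{Branches.} For $z,y\in G$, run a Brownian motion from $z$ until its local time at $y$ equals $t^2$, and discard the paths for which this never happens. Let $\beta^G_{z,y}$ be the integral of this sub-probability measure against $dt/\pi$ on $(0,\infty)$. With killing $k$, the path hits $y$ with probability $g_k(z,y)/g_k(y,y)$, and its total local time there is then exponential with mean $2g_k(y,y)$. Hence
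\begin{equation}\label{beta}
\int e^{-\langle k,\ell_\gamma\rangle}\beta^G_{z,y}(d\gamma)=\frac{g_k(z,y)}{\sqrt{2\pi g_k(y,y)}}.
\end{equation}

Orient the edges arbitrarily. A point $w$ inside an edge has two sides $w^-$ and $w^+$, which are boundary points of $G\setminus w$. For a point $u$ of the same edge at distance $r$ from $w$, let $\nu_{w,u}$ be the measure on excursions from $w$ to $u$ inside the segment $[w,u]$. It is $1/r$ times the law of a three-dimensional Bessel process started at $w$ and stopped at $u$. Taking $u$ on the side $w^\pm$, we define $\beta^{G\setminus w}_{w^\pm,y}$ by concatenating two paths under $\nu_{w,u}\otimes\beta^{G\setminus w}_{u,y}$. By the strong Markov property, the choice of $u$ is irrelevant as long as $y$ is not strictly between $w$ and $u$.

\emph{Trees.} Let $z$ be a point or a side, and let $A\subset G$ be finite and non-empty. The measure on Brownian trees with root $z$ and leaves $A$ is defined recursively by
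\begin{equation}\label{tree}
\T^G_{z,\{x\}}=2\beta^G_{z,x},\qquad
\T^G_{z,A}=\sum_{(A^-,A^+)}\int_G dw\;\beta^G_{z,w}\otimes\T^{G\setminus w}_{w^-,A^-}\otimes\T^{G\setminus w}_{w^+,A^+}\quad(|A|\ge2).
\end{equation}
The sum is over ordered partitions of $A$ into two non-empty sets. A tree with several leaves is thus a triple $T=(\gamma,T^-,T^+)$, and we call $w$ its first branch point. We write $\ell_T$ for the sum of the local times of all the branches. The \emph{trace} $\{\ell_T>0\}$ is open and connected. It contains the leaves, the branch points, and the root when the root is a point.

\emph{Avoidance.} A family of trees $(T_1,\dots,T_m)$ is \emph{admissible} for $\cL$ if each $T_j$ is admissible for $\cL$ and the $m$ traces lie in distinct components of $\{\Lambda+\sum_j\ell_{T_j}>0\}$. A tree with one leaf is always admissible. A tree $(\gamma,T^-,T^+)$ with first branch point $w$ is admissible for $\cL$ if the pair $(T^-,T^+)$ is admissible for $\cL^w$. Note that nothing is required of $\gamma$.

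\medbreak
For points $z_1,\dots,z_m$ and finite non-empty sets $A_1,\dots,A_m$, let $\cE=\cE(z_1,A_1;\dots;z_m,A_m)$ be the event that the clusters $\cC(z_j)$ are distinct and $A_j\subset\cC(z_j)$ for all $j$. We allow $z_j\in A_j$, so that every partition of a finite set into clusters is an event of this form.

\begin{theorem}[Switching for all connection patterns]\label{main}
For every cable-graph $G$ and every measurable functional $F\ge0$,
\begin{equation}\label{id}
E\Big[F(\Lambda)\prod_{j=1}^m\sqrt{\Lambda(z_j)}\,;\,\cE\Big]
=\int\prod_{j=1}^m\T^G_{z_j,A_j}(dT_j)\;
E\Big[F\Big(\Lambda+\sum_{j=1}^m\ell_{T_j}\Big);\,(T_j)_{j\le m}\text{ admissible for }\cL\Big].
\end{equation}
\end{theorem}

The loop-soup on the right is an unconditioned loop-soup in all of $G$. The weight on the left can be absorbed into $F$, so that (\ref{id}) gives both $P[\cE]$ and the law of $\Lambda$ given $\cE$. The weight also disappears when one disintegrates both sides according to the occupation times at the marked points. For two points, this disintegration is Werner's description with an odd number of excursions (Remark \ref{two}).

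In that description, $\Lambda$ is the sum of $\Lambda^{\{x,y\}}$ and an independent field. The next result says exactly how far this feature extends. We say that $o\in G$ \emph{separates} three points if every path joining two of them visits $o$. The point $o$ may be one of the three.

\begin{theorem}[When independence survives]\label{indep}
Let $G$ be connected, let $X\subset G$ be finite with $|X|\ge2$, and fix positive numbers $(a_x)_{x\in X}$. Let $\Lambda^*$ have the law of $\Lambda$ given that $X$ lies in a single cluster and that $\Lambda(x)=a_x^2$ for all $x\in X$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Lambda^*$ has the law of $\Lambda^X+\xi$ for some random continuous function $\xi\ge0$ independent of $\Lambda^X$.
\item[(ii)] Any three distinct points of $X$ are separated by some point of $G$.
\end{enumerate}
\end{theorem}

In high dimensions, the avoidance conditions become local and contribute one constant per branch point. Let $G$ be the cable-graph of $\Z^d$ with unit edges. Let $n_{w^\pm}$ be the measure on paths that follow $\nu_{w,u}$ on the side $w^\pm$ and then a Brownian motion from $u$, restricted to the paths that never return to $w$. Identifying one edge with $[0,1]$, put
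\[
\theta=\sqrt{\frac{2}{\pi g(0,0)}},\qquad
\lambda=2d\int_0^1\frac{(n_{w^-}\otimes n_{w^+}\otimes P)[\mathcal D_w]}{\sqrt{2\pi g(w,w)}}\,dw ,
\]
where $\mathcal D_w$ is the event that the traces of the two paths are disjoint and meet no common cluster of $\cL^w$. Let $\mathbf g$ be the Green's function of $-\Delta$ in $\R^d$. Let $\mathfrak T_n$ be the set of trees, up to isomorphism, with leaves labelled $0,\dots,n$ and with $n-1$ other vertices, all of degree three. We number these other vertices $n+1,\dots,2n-1$ in some way.

\begin{theorem}[Multi-point functions for $d\ge7$]\label{high}
Let $d\ge7$. Then $0<\lambda<\infty$. For $n\ge2$, distinct $y_0,\dots,y_n\in\R^d$ and lattice points $x_i=Ny_i+O(1)$,
\[
\lim_{N\to\infty}N^{(d-4)n+2}\,P[x_0\lr\cdots\lr x_n]
=\theta^{n+1}\lambda^{n-1}\sum_{\mathfrak t\in\mathfrak T_n}\int\prod_{\{i,j\}\in\mathfrak t}\mathbf g(y_i-y_j)\,dy_{n+1}\cdots dy_{2n-1},
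\]
where the product is over the edges of $\mathfrak t$, and the integrals are finite.
\end{theorem}

Some comments on these statements and on earlier work are in order.
\begin{enumerate}
\item Cai and Ding \cite{CD} proved that the rescaled multi-point functions converge for $d=3,4,5$. For $d>6$, they conjectured the analogue of the result of Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS} on Bernoulli percolation (see also Blanc-Renaudie and Hutchcroft \cite{BH}). Theorem \ref{high} proves this conjecture. Bounds up to constants were outlined in \cite[Section 6.1]{W}. We do not obtain asymptotics for $d=6$, where logarithmic corrections occur \cite{G}, although Theorem \ref{main} holds there too.

\item Dropping the avoidance conditions in (\ref{id}) gives a bound of the same type as the tree-graph inequality of Aizenman and Newman \cite{AN}. Theorem \ref{main} can be viewed as an exact version of that inequality for this model.

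\item The proof of Theorem \ref{main} combines Russo's formula with Gaussian integration by parts, which is the mechanism behind the random walk representation of \cite{BFS} and Dynkin's isomorphism. The branch points are pivotal points. Differential formulas obtained by shifting the cable-graph GFF appear in \cite{DPR}, and pivotal edges are studied in \cite{CD2}. The picture on a single edge, with two Bessel pieces meeting at a zero, is that of Zambotti's integration by parts formula \cite{Z}.
\end{enumerate}

Sections \ref{S2}, \ref{S3} and \ref{S4} contain the proofs of Theorems \ref{main}, \ref{indep} and \ref{high} respectively.

\section{Proof of the switching property for trees}\label{S2}

The proof is an induction based on two lemmas. The first one produces a branch point. Given $z$ and $A$, we subdivide the edges so that $z$ and the points of $A$ are vertices, and so that there are no self-loops or multiple edges. This does not affect (\ref{id}). An edge is \emph{inner} if neither of its ends is a boundary point.

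\begin{lemma}[The branching lemma]\label{branch}
If $|A|\ge2$, then $E[F(\Lambda)\sqrt{\Lambda(z)};A\subset\cC(z)]$ is equal to
\[
\sum_{e=(u,v)}\sum_{(A^-,A^+)}\int_e dw\int\beta^G_{z,w}(d\gamma)\,\nu_{w,u}(d\eta^-)\,\nu_{w,v}(d\eta^+)\,
E\Big[F(\Lambda+\ell_\gamma+\ell_{\eta^-}+\ell_{\eta^+})\sqrt{\Lambda^w(u)\Lambda^w(v)};\cE^w\Big].
\]
Here the first sum is over the inner edges, each with its chosen orientation, and $\cE^w$ is the event $\cE(u,A^-;v,A^+)$ for the loop-soup $\cL^w$.
\end{lemma}

\begin{lemma}[From one cluster to several]\label{glue}
Suppose that (\ref{id}) holds on all cable-graphs when $m=1$ and $|A_1|\le n$. Then it holds on all cable-graphs for every $m$, provided that $|A_j|\le n$ for all $j$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} from the two lemmas]
By Lemma \ref{glue}, it is enough to treat $m=1$, by induction on $|A|$. For $A=\{x\}$, the independence of the signs and Gaussian regression give
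\[
E_k\big[|\Gamma(z)|;z\lr x\big]=E_k[\Gamma(z)\sgn\Gamma(x)]
=\frac{g_k(z,x)}{g_k(x,x)}E_k|\Gamma(x)|=\frac{2g_k(z,x)}{\sqrt{2\pi g_k(x,x)}}.
\]
Multiplying by $E[e^{-\langle k,\Lambda\rangle}]$ and using (\ref{beta}), we get (\ref{id}) for $F=e^{-\langle k,\cdot\rangle}$. These functionals determine a finite measure on non-negative continuous functions, so (\ref{id}) holds for all $F$.

Now let $|A|\ge2$. In Lemma \ref{branch}, condition on the loops that visit $w$. By the induction hypothesis and Lemma \ref{glue}, we may apply (\ref{id}) in $G\setminus w$ to the event $\cE^w$. This replaces $\sqrt{\Lambda^w(u)\Lambda^w(v)}\,1_{\cE^w}$ by the addition of two trees $S^-,S^+$, chosen under $\T^{G\setminus w}_{u,A^-}\otimes\T^{G\setminus w}_{v,A^+}$ and forming an admissible pair for $\cL^w$. Let $T^\pm$ be obtained by attaching $\eta^\pm$ to the beginning of the first branch of $S^\pm$.

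In $G\setminus w$, the segment $(u,w)$ is a dead end that can only be entered through $u$, and $u$ is in the trace of $S^-$. The same holds for $(w,v)$ and $S^+$. Hence $(T^-,T^+)$ is admissible for $\cL^w$ if and only if $(S^-,S^+)$ is.

Next, edges that are not inner contribute nothing to the integral in (\ref{tree}). Indeed, if a point of such an edge is removed, no vertex can be reached from one of its two sides. Applied in $G\setminus w$, this shows that the first branch of a tree with leaves $A^\pm$ never ends in $(u,w)$ or $(w,v)$. The trees $T^\pm$ are therefore distributed according to $\T^{G\setminus w}_{w^\pm,A^\pm}$. Applied in $G$, it shows that $\sum_e\int_e dw$ can be replaced by $\int_Gdw$. We have obtained the right-hand side of (\ref{id}) for the tree $(\gamma,T^-,T^+)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{branch}]
Fix a killing measure with a continuous density, also denoted by $k$, and put $h=g_k(z,\cdot)$. Let $H$ be the event that $A$ lies in a single cluster on which $\Gamma>0$. Since the signs are independent,
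\begin{equation}\label{sign}
E_k\big[|\Gamma(z)|;A\subset\cC(z)\big]=2E_k[\Gamma(z);H].
\end{equation}

\emph{Step 1: Integration by parts.} Call an inner edge open if $\Gamma>0$ on all of it. Then $H$ is the event that $A$ is connected by open edges. For two points $y,y'$ of an edge, let $c(y,y')$ be the Laplace transform at $k$ of $\nu_{y,y'}$. Let $V$ be the set of vertices. Given $\Gamma|_V$, the edges are independent, and by (\ref{lupu}) the edge $e=(u,v)$ is open with probability
\[
p_e=1-e^{-2c(u,v)\Gamma(u)^+\Gamma(v)^+}.
\]
The function $f=P_k[H\mid\Gamma|_V]$ is affine in each $p_e$. Its slope $\pi_e$ is the conditional probability that $e$ is pivotal for $H$, and this event does not involve the interior of $e$.

Take finite sets $V_N\uparrow V$ containing $z$, and condition on $\Gamma|_{V\setminus V_N}$. The remaining vertex values are Gaussian, with a covariance $g_{k,N}$ that increases to $g_k$. As a function of these values, $f$ is bounded and locally Lipschitz, and its gradient grows at most linearly. Gaussian integration by parts gives
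\[
E_k\Big[\big(\Gamma(z)-E_k[\Gamma(z)\mid\Gamma|_{V\setminus V_N}]\big)f\Big]=\sum_{u\in V_N}g_{k,N}(z,u)E_k[\partial_uf].
\]
The conditional expectation has variance $g_k(z,z)-g_{k,N}(z,z)\to0$, and $\partial_uf\ge0$. By monotone convergence,
\begin{equation}\label{russo}
E_k[\Gamma(z);H]=2\sum_{e=(u,v)}E_k\Big[1_{a,b>0}\;c(u,v)\big(h(u)b+h(v)a\big)e^{-2c(u,v)ab}\,\pi_e\Big],
\end{equation}
where $a$ and $b$ stand for $\Gamma(u)$ and $\Gamma(v)$.

\emph{Step 2: An identity on one edge.} For $w\in e$, let $\varrho_w(a,b)$ be the density at $0$ of $\Gamma(w)$ under $P_k$, given $\Gamma(u)=a$ and $\Gamma(v)=b$. We claim that, for $a,b>0$ and any solution of $h''=kh$ on $e$,
\begin{equation}\label{edge}
c(u,v)\big(h(u)b+h(v)a\big)e^{-2c(u,v)ab}=ab\int_eh(w)\,c(u,w)\,c(w,v)\,\varrho_w(a,b)\,dw.
\end{equation}
This applies to $h=g_k(z,\cdot)$ because $z$ is a vertex.

Suppose first that $k=0$ on $e=[0,L]$, so that $c(y,y')=1/|y-y'|$. By linearity and symmetry, we can take $h(w)=1-w/L$. If $\mathsf p_t$ is the centered Gaussian density with variance $t$, the right-hand side is
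\[
\frac{b}{L\,\mathsf p_L(a-b)}\int_0^L\frac aw\,\mathsf p_w(a)\,\mathsf p_{L-w}(b)\,dw
=\frac bL\,\frac{\mathsf p_L(a+b)}{\mathsf p_L(a-b)}=\frac bL\,e^{-2ab/L},
\]
as required. The first equality is the decomposition of a Brownian path from $a$ to $-b$ at its first zero.

For general $k$, choose a positive solution $\psi$ of $\psi''=k\psi$ on $e$, and put $s(w)=\int_u^w\psi^{-2}$. As functions of $s$, the process $\Gamma/\psi$ is a standard Brownian bridge (given its end values) and $h/\psi$ is affine. Moreover,
\[
1/c(y,y')=\psi(y)\psi(y')\,|s(y)-s(y')|,\qquad dw=\psi(w)^2ds,
\]
and the density at $0$ of $\Gamma(w)/\psi(w)$ is $\psi(w)\varrho_w(a,b)$. These substitutions turn (\ref{edge}) into the identity just proved, for $a/\psi(u)$, $b/\psi(v)$ and $h/\psi$.

\emph{Step 3: Cutting at $w$.} The density at $0$ of $\Gamma(w)$ is $(2\pi g_k(w,w))^{-1/2}$, and conditioning on $\Gamma(w)=0$ gives the GFF in $G\setminus w$. Thus
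\[
E_k\big[\varrho_w(\Gamma(u),\Gamma(v))\,\Gamma(u)^+\Gamma(v)^+\pi_e\big]
=\frac{E_k^{G\setminus w}[\Gamma(u)^+\Gamma(v)^+;e\text{ pivotal}]}{\sqrt{2\pi g_k(w,w)}}.
\]
When $\Gamma(u)$ and $\Gamma(v)$ are positive, $e$ is pivotal exactly when one of the disjoint events $\cE(u,A^-;v,A^+)$ occurs in $G\setminus w$. On each of these events, the signs at $u$ and $v$ are independent, so both are positive with probability $1/4$. This cancels the factors $2$ in (\ref{sign}) and (\ref{russo}), and we get
\begin{multline*}
E_k\big[|\Gamma(z)|;A\subset\cC(z)\big]\\
=\sum_{e=(u,v)}\sum_{(A^-,A^+)}\int_e\frac{g_k(z,w)}{\sqrt{2\pi g_k(w,w)}}\,c(u,w)\,c(w,v)\,
E_k^{G\setminus w}\big[|\Gamma(u)\Gamma(v)|;\cE(u,A^-;v,A^+)\big]\,dw.
\end{multline*}
Multiply by $E[e^{-\langle k,\Lambda\rangle}]=E[e^{-\langle k,\Lambda^w\rangle}]\,E[e^{-\langle k,\Lambda-\Lambda^w\rangle}]$ and use (\ref{beta}). This gives the lemma for $F=e^{-\langle k,\cdot\rangle}$, and hence for all $F$.
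\end{proof}

\begin{proof}[Proof of Lemma \ref{glue}]
We first record a restriction property. Let $\cC$ be a connected open set and $G'=G\setminus\overline\cC$. Then $\T^{G'}_{z,A}$ is the restriction of $\T^G_{z,A}$ to the trees whose trace avoids $\cC$, where both measures are zero if $A\cup\{z\}\not\subset G'$. Indeed, each branch measure in $G'$ is the restriction of the corresponding measure in $G$ to the paths that stay in $G'$. Also, $\partial\cC$ is countable, and a branch that visits a given point almost surely has positive local time near it. So, up to a null set, a tree stays in $G'$ exactly when its trace avoids $\cC$.

We now argue by induction on $m$. Let $\phi\ge0$ be a continuous function such that $\cC=\{\phi>0\}$ is connected. Let $\Psi(\phi)$ be the common value of the two sides of (\ref{id}) for the graph $G\setminus\overline\cC$, the data $(z_j,A_j)_{j\ge2}$ and the functional $F(\phi+\cdot)$. By the Markov property at $\cC(z_1)$, the left-hand side of (\ref{id}) is
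\[
E\big[\Psi(\Lambda1_{\cC(z_1)})\sqrt{\Lambda(z_1)};A_1\subset\cC(z_1)\big].
\]
By the case $m=1$, this is equal to
\begin{equation}\label{mid}
\int\T^G_{z_1,A_1}(dT_1)\,E\big[\Psi\big((\Lambda+\ell_{T_1})1_{\cC_1}\big);T_1\text{ admissible}\big],
\end{equation}
where $\cC_1$ is the union of the trace of $T_1$ and the clusters of $\cL$ that meet it.

The family $(T_1,\dots,T_m)$ is admissible exactly when $T_1$ is admissible, the other traces avoid $\cC_1$, and $(T_2,\dots,T_m)$ is admissible for the loops outside $\cC_1$. The first of these conditions involves only $T_1$ and the loops in $\cC_1$. Condition on these in the right-hand side of (\ref{id}). By the Markov property and the restriction property, the remaining integral is $\Psi((\Lambda+\ell_{T_1})1_{\cC_1})$. So the right-hand side is also equal to (\ref{mid}).
\end{proof}

\begin{remark}[The odd number of excursions]\label{two}
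Take $m=1$, $A_1=\{x\}$ and $z_1=z\ne x$. Let $J=\{z,x\}$, $c=c_{zx}$ and $D=q_zq_x-c^2$. Then $g_k(z,x)=c/D$ and $g_k(x,x)=q_z/D$, and $E[e^{-\langle k,\Lambda\rangle}]$ is a constant times $D^{-1/2}E[e^{-\langle k,\Lambda^J\rangle}]$. The Laplace transform of the right-hand side of (\ref{id}) is therefore a constant times $E[e^{-\langle k,\Lambda^J\rangle}]$ times
\[
\frac{c}{\sqrt{q_z}\,D}=\sqrt{\frac2\pi}\int_0^\infty\!\!\int_0^\infty a\,e^{-q_za^2/2}\,e^{-q_xb^2/2}\sinh(cab)\,da\,db,
\]
as one checks by expanding in powers of $c$. The integrand corresponds to occupation times $a^2$ at $z$ and $b^2$ at $x$. Its last three factors describe independent Poisson processes of excursions from $z$ to $z$, from $x$ to $x$ and from $z$ to $x$, the last one being conditioned to have odd cardinality. This is \cite[Theorem 2]{W}.
\end{remark}

\section{When can the added field be independent?}\label{S3}

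We now prove Theorem \ref{indep}. Statement (i) says that
\[
R(k):=E[e^{-\langle k,\Lambda^*\rangle}]\big/E[e^{-\langle k,\Lambda^X\rangle}]
\]
is the Laplace transform of a random continuous function $\xi\ge0$. Let $H$ be the event that $X$ lies in a single positive cluster. Take a finite set $J\supset X$, put $B=J\setminus X$, and let $Q_B$ be the restriction of $Q(k)$ to $B\times B$. The fields $\Lambda^*$ and $\Lambda^X$ are distributed as $\Gamma^2$ given $H\cap\{\Gamma|_X=a\}$ and given $\{\Gamma|_X=0\}$ respectively. Writing both Laplace transforms with the density of $\Gamma|_J$ under $P_k$, we get
\begin{equation}\label{R}
R(k)=\kappa\,(\det Q_B)^{1/2}\int_{(0,\infty)^B}e^{-b\cdot Qb/2}\,P_k\big[H\mid\Gamma|_J=b\big]\prod_{v\in B}db_v .
\end{equation}
Here $b_x=a_x$ for $x\in X$. Throughout this section, $\kappa$ denotes positive constants that do not depend on $k$.

Choose a minimal subtree $\mathcal T$ of $G$ containing $X$, and let $J$ consist of $X$ and the branch points of $\mathcal T$. The set $J$ cuts $\mathcal T$ into \emph{segments}. A \emph{shortcut} is a simple path that meets $\mathcal T$ only at its two ends, these ends not lying in a common closed segment. We show that (i) and (ii) both hold if there is no shortcut, and both fail otherwise.

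\subsection{The case without a shortcut}
We need a positivity property of Gaussian vectors.

\begin{lemma}\label{pos}
Let $\rho$ be a symmetric matrix indexed by a finite set $B$, with non-negative entries and zero diagonal, such that $I-\rho$ is positive definite. Let $\phi$ be a centered Gaussian vector with covariance $\Sigma=(I-\rho)^{-1}$. For all integers $m_v\ge0$ and all $S\subset B$,
\[
E\Big[\prod_{v\in B}\phi_v^{m_v}\prod_{v\in S}\sgn\phi_v\Big]
\]
is the sum of a power series in the entries of $\rho$ with non-negative coefficients.
\end{lemma}

\begin{proof}
Call such functions of $\rho$ positive series. Since $\Sigma=\sum_j\rho^j$, each $\Sigma_{uv}$ is the generating series of the paths from $u$ to $v$. Decomposing paths at their visits to $v$ gives
\[
\Sigma_{uv}/\sqrt{\Sigma_{vv}}=f_{uv}(1-r_v)^{-1/2},
\]
where $f_{uv}$ counts the paths from $u$ stopped on hitting $v$, and $r_v$ counts the paths from $v$ stopped at their first return. Similarly, the correlation of $\phi_u$ and $\phi_v$ is
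\[
\chi_{uv}=t_{uv}(1-t_{uu})^{-1/2}(1-t_{vv})^{-1/2},
\]
where $t$ counts the excursions away from $\{u,v\}$ with the indicated ends. Both expressions are positive series. Note also that conditioning on $\phi_v=0$ amounts to deleting $v$ from $B$.

We use induction on $\sum_vm_v+|S|$, the case where this is zero being trivial. If $m_u\ge1$ for some $u$, write the product as $\phi_uf$ and use $E[\phi_uf]=\sum_v\Sigma_{uv}E[\partial_vf]$. When $f$ contains a positive power of $\phi_v$, the derivative lowers this power. When $f$ contains only $\sgn\phi_v$, the derivative replaces it by $2\delta_0(\phi_v)$. The corresponding term is then $2\Sigma_{uv}(2\pi\Sigma_{vv})^{-1/2}$ times an expectation of the same type on $B\setminus\{v\}$. All the terms are positive series by induction.

If all the $m_v$ vanish, the expectation $M$ depends only on the correlations. Plackett's formula \cite{P} gives
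\[
\frac{\partial M}{\partial\chi_{uv}}=\frac2\pi\,(1-\chi_{uv}^2)^{-1/2}\,E\Big[\prod_{y\in S\setminus\{u,v\}}\sgn\phi_y\;\Big|\;\phi_u=\phi_v=0\Big]
\]
for distinct $u,v\in S$, and this is a positive series by induction. By the chain rule, $\frac d{ds}M(s\rho)$ is a power series in $s$ and $\rho$ with non-negative coefficients. As $M(0)=0$, we conclude by integrating over $s\in[0,1]$.
\end{proof}

Suppose that there is no shortcut. Consider a simple path between two points of $J$ that visits no other point of $J$. Its ends are the two ends of a segment. This is immediate if it meets $\mathcal T$ only at its ends. Otherwise it meets an open segment, and its successive visits to $\mathcal T$ in either direction stay in the closure of that segment.

Every path in $G$ thus induces a nearest-neighbour walk on the tree $J$, whose edges are the segments. In particular, three points of $X$ are separated by their median in this tree, and (ii) holds.

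The leaves of this tree belong to $X$. So $H$ occurs exactly when the two ends of every segment are joined by a positive path that avoids the rest of $J$. These events involve distinct components of $G\setminus J$, and are independent given $\Gamma|_J$. By (\ref{lupu}) and (\ref{R}),
\[
R(k)=\kappa\,(\det Q_B)^{1/2}\int_{(0,\infty)^B}\prod_{v\in J}e^{-q_vb_v^2/2}\prod_{\text{segments }uv}\sinh(c_{uv}b_ub_v)\prod_{v\in B}db_v .
\]
Expand in power series the factors $\sinh$ of the segments with an end in $X$. The other segments form a forest on $B$. If $S$ is the set of its vertices of odd degree, the product of their factors is
\[
2^{-|B|}\sum_{\sigma\in\{\pm1\}^B}\Big(\prod_{v\in S}\sigma_v\Big)\exp\Big(\sum_{uv}c_{uv}\sigma_u\sigma_vb_ub_v\Big),
\]
where the inner sum is over the edges of the forest. Each term of the expansion is therefore $\prod_{x\in X}e^{-q_xa_x^2/2}$, times a monomial in the $c_{uv}$ with a positive coefficient, times
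\[
E\Big[\prod_{v\in B}|\phi_v|^{m_v}\prod_{v\in S}\sgn\phi_v\Big],
\]
where $\phi$ is centered Gaussian with covariance $Q_B^{-1}$. Write $|\phi_v|=\phi_v\sgn\phi_v$ and apply Lemma \ref{pos} to $(\sqrt{q_v}\phi_v)_{v\in B}$. We see that $R(k)$ is a convergent sum, with non-negative coefficients independent of $k$, of products of the functions
\[
e^{-q_xa_x^2/2},\qquad c_{uv},\qquad q_v^{-1/2}=\sqrt{2/\pi}\int_0^\infty e^{-q_vt^2/2}\,dt.
\]
Each of these is the Laplace transform of a finite measure on non-negative continuous functions, and so the same is true of $R$. Since $R(0)=1$, this proves (i).

\subsection{The case with a shortcut}
Let $K$ be the union of $\mathcal T$ and a shortcut, and add the two ends of the shortcut to $J$. Then $K$ has exactly one cycle, which contains $r\ge3$ points of $J$. Each of these belongs to $X$ or carries a pendant tree with leaves in $X$. Three of them give three points of $X$, two of which remain connected in $K$ after the removal of any single point. So (ii) fails.

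Assume that (i) holds. We will exhibit an event of negative probability for $\xi$.

\emph{Step 1: Reduction to $K$.} We may let atoms of $k$ outside $J$ tend to infinity. On the one hand, this restricts $E[e^{-\langle k,\xi\rangle}]$ to the event that $\xi$ vanishes at these points. On the other hand, by (\ref{lupu}) and dominated convergence, (\ref{R}) converges to the same expression with these points turned into boundary points. We put such an infinite atom near the beginning of each of the finitely many half-edges that leave $K$.

The event $H$ now means that all the pendant segments, and at least $r-1$ of the $r$ arcs of the cycle, are open. Let $c_1,\dots,c_r$ be the coefficients $c_{uv}$ of the arcs, and put $\mu_i=c_ib_ub_v$ when the $i$-th arc has ends $u$ and $v$. By (\ref{lupu}), the arcs contribute to the integrand in (\ref{R}) the factor
\begin{multline}\label{arcs}
\sum_ie^{-\mu_i}\prod_{j\ne i}2\sinh\mu_j+\prod_j2\sinh\mu_j\\
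=2^{r-1}\Big(\sum_i\cosh\mu_i\prod_{j\ne i}\sinh\mu_j-(r-2)\prod_j\sinh\mu_j\Big).
\end{multline}
From now on, we only add killing inside the arcs. Then $R$ is an analytic function of $c=(c_1,\dots,c_r)$ and of the vector $q$ of the diagonal entries of $Q$ on the cycle, as long as $Q$ is positive definite. Neither $\det Q_B$ nor $\cosh\mu_i$ has a term of degree one in $c$. So (\ref{arcs}) shows that, near $c=0$,
\begin{equation}\label{exp}
R=\sum_i\Big(\prod_{j\ne i}c_j\Big)U_i(q,c)-\Big(\prod_jc_j\Big)U(q,c),
\end{equation}
where $U_i$ and $U$ are analytic, $U_i$ does not depend on $c_i$, and $U(q,0)>0$. The last property uses $r\ge3$.

\emph{Step 2: Isolating the negative term.} Cut the $i$-th arc into three parts by two points $w_i$ and $w_i'$, and put an atom of mass $1/\eps$ inside each part. For a subset $I$ of the $2r$ points $w_i,w_i'$, let $k_I$ consist of all the atoms placed so far and of infinite atoms on $I$. By inclusion-exclusion,
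\begin{equation}\label{ie}
\sum_I(-1)^{|I|}R(k_I)=E\big[e^{-\langle k_\emptyset,\xi\rangle};\ \xi(w_i)>0\text{ and }\xi(w_i')>0\text{ for all }i\big]\ge0.
\end{equation}

Consider the matrix $Q(k_\emptyset)$ for the set $J$ enlarged by these $2r$ points. The three parts of the $i$-th arc have coefficients $\alpha_1,\alpha_2,\alpha_3$, each asymptotic to a positive multiple of $\eps$ as $\eps\to0$. The diagonal entries $t,t'$ at $w_i,w_i'$ have positive finite limits. The matrix $Q(k_I)$ for $J$ is obtained by deleting the points of $I$ and eliminating the other added points by a Schur complement. It follows that
\[
c_i=\frac{\alpha_1\alpha_2\alpha_3}{tt'-\alpha_2^2}\asymp\eps^3\quad\text{if }w_i,w_i'\notin I,\qquad c_i=0\quad\text{otherwise}.
\]
The elimination also lowers the diagonal entry at the end of the arc next to $w_i$. The amount is $0$ if $w_i\in I$, it is $\alpha_1^2/t$ if $w_i\notin I$ and $w_i'\in I$, and it is
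\[
\frac{\alpha_1^2}{t-\alpha_2^2/t'}=\frac{\alpha_1^2}t+O(\eps^4)
\]
if $w_i,w_i'\notin I$. The other end is symmetric. So each of $w_i$ and $w_i'$ changes $q$ by $O(\eps^2)$, and the two changes add up with an error $O(\eps^4)$. The limit of $q$ as $\eps\to0$ does not depend on $I$, and the limiting matrix $Q$ is positive definite.

By Taylor's formula, the alternating sum of $U_i$ over the four possibilities for $I\cap\{w_i,w_i'\}$ is $O(\eps^4)$. The first sum in (\ref{exp}) thus contributes $O(\eps^{3(r-1)+4})=O(\eps^{3r+1})$ to the left-hand side of (\ref{ie}). The last term in (\ref{exp}) contributes only for $I=\emptyset$, and its contribution is negative and of order $\eps^{3r}$. This contradicts (\ref{ie}) for small $\eps$, and completes the proof of Theorem \ref{indep}. \qed

\section{Consequences for multi-point functions in high dimensions}\label{S4}

We now prove Theorem \ref{high}. Let $d\ge7$ and put $\tau(x)=(1+|x|)^{2-d}$. We use the standard bounds
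\begin{equation}\label{conv}
\tau*\tau(x)\le C(1+|x|)^{4-d},\qquad\tau*\tau*\tau(x)\le C(1+|x|)^{6-d}
\end{equation}
on $\Z^d$. We also use that $g(x,y)\sim\mathbf g(x-y)$ as $|x-y|\to\infty$, and that $g(w,w)$ is bounded above and below. Theorem \ref{main} gives
\begin{equation}\label{start}
P[x_0\lr\cdots\lr x_n]=\int\T^G_{x_0,\{x_1,\dots,x_n\}}(dT)\,E[Y;T\text{ admissible}],\qquad Y=\big(\Lambda(x_0)+\ell_T(x_0)\big)^{-1/2}.
\end{equation}
When (\ref{tree}) is unfolded, this becomes a sum over $\mathfrak t\in\mathfrak T_n$ and over $2^{n-1}$ assignments of sides, and an integral over the positions of the $n-1$ branch points. Given these data, the $2n-1$ branches are chosen under a product measure. We call the branch points and the $x_i$ the \emph{nodes}.

\subsection{The nodes are far apart}
Consider a branch from $w^\pm$ to $y$. Its mass can only increase if we allow it to visit the earlier branch points. By (\ref{beta}), this mass is then at most
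\[
r^{-1}g^{G\setminus w}(u,y)\,\big(2\pi g^{G\setminus w}(y,y)\big)^{-1/2},
\]
where $u$ is at a small distance $r$ from $w$ on the appropriate side. The slope $r^{-1}g^{G\setminus w}(u,y)$ is the probability that a Brownian motion from $y$ reaches $w$ from that side, so it is at most $1$. Moreover,
\begin{equation}\label{slope}
g^{G\setminus w}(u,y)=g(u,y)-g(w,y)+P_u[\text{avoid }w]\,g(w,y),
\end{equation}
which is at most $Cr|w-y|^{2-d}$ for $|w-y|\ge2$. Finally, $g^{G\setminus w}(y,y)\ge C^{-1}(|w-y|\wedge1)$. The mass of the branch is therefore at most
\[
C\big(|w-y|^{-1/2}\wedge|w-y|^{2-d}\big).
\]
The same bound holds for the first branch, from $x_0$ to $w$, even with the weight $Y$. Indeed, $Y\le\zeta^{-1/2}$, where $\zeta$ is the local time of this branch at $x_0$ before it hits $w$, and under the normalized measure $\zeta$ is exponential with mean $2g^{G\setminus w}(x_0,x_0)$.

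For large $N$, the branches whose ends are within distance $1$ cannot form a chain joining two of the $x_i$. We can therefore integrate the branch points over their edges one at a time, each against at most one singularity $|w-y|^{-1/2}$. What remains is a lattice sum of $\prod\tau$ over the edges of $\mathfrak t$. Since
\[
(2n-1)(d-2)-(n-1)d=(d-4)n+2,
\]
this sum is at most $CN^{-(d-4)n-2}$ times the integral in the theorem. The same comparison holds when the positions are restricted to a union of lattice cells.

That integral is finite. Indeed, for fixed $y\ne y'$ and $d>4$,
\[
\int\mathbf g(w-y)\,\mathbf g(w-y')\,\mathbf g(w-w')\,dw\le C_{y,y'}\big(\mathbf g(w'-y)+\mathbf g(w'-y')\big),
\]
and one can repeatedly integrate out a vertex adjacent to two leaves.

Consequently, the configurations in which two nodes are within distance $\delta N$, or a node is beyond distance $N/\delta$ from the origin, contribute a negligible amount to the limit when $\delta\to0$. On the other configurations, the integrand is $O(N^{-(2n-1)(d-2)})$. By dominated convergence, it suffices to find its asymptotics when the rescaled nodes converge to distinct points and each branch point has a fixed position within its edge. Constants may now depend on these data.

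\subsection{The avoidance conditions are local}
By (\ref{slope}), the mass of a branch from $w^\pm$ to $y$ is asymptotic to
\begin{equation}\label{mass}
|n_{w^\pm}|\;\mathbf g(w-y)\,\big(2\pi g(y,y)\big)^{-1/2},
\end{equation}
where $|n_{w^\pm}|$ is the total mass. The removal of the earlier branch points plays no role here, as they are at distance of order $N$. For the first branch, the factor $|n_{w^\pm}|$ is absent.

We now normalize the branches, so that they become independent random paths. After its initial Bessel piece, a branch ending at $y$ is a Brownian motion conditioned to hit $y$ before the removed points, followed by excursions from $y$ during a local time of bounded mean. The Markov property and the asymptotics of $g$ give the following facts for a branch from $w^\pm$ to $y$.
\begin{enumerate}
\item[(a)] It visits a vertex $v$ with probability at most $C(\tau(v-w)+\tau(v-y))$.
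\item[(b)] Its part up to the first exit from the ball $B(w,K)$ converges in total variation, after translation, to the corresponding part under $n_{w^\pm}/|n_{w^\pm}|$.
\item[(c)] For fixed $L$, the probability that it returns to $B(w,L)$ after this exit tends to $0$ when $N\to\infty$ and then $K\to\infty$.
\end{enumerate}

For a branch point $w$, let $\mathcal A_w$ be the event that the two subtrees $T^\pm$ issued from $w$ are not joined, directly or by loops that avoid $w$ and the earlier branch points on the way from the root. The tree is admissible exactly when all the $\mathcal A_w$ occur. Let $\mathcal A_w^K$ be the analogous event for the two branches issued from $w$, stopped when they exit $B(w,K)$, and for the loops of $\cL^w$ contained in this ball. For large $N$, we have $\mathcal A_w\subset\mathcal A^K_w$. We claim that
\begin{equation}\label{loc}
\lim_{K\to\infty}\limsup_{N\to\infty}P[\mathcal A^K_w\setminus\mathcal A_w]=0.
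\end{equation}

If $\mathcal A_w$ fails, there are points in the traces of $T^-$ and $T^+$ that coincide or lie in the same cluster of $\cL^w$. Each of them is within distance $1$ of a vertex visited by its subtree. By (a), the two-point bound and independence, the probability that this happens with one of the two points outside $B(w,L)$ is at most
\[
C\sum_{p,p'}\ \sum_{v,v':\ |v-w|\vee|v'-w|\ge L-1}\tau(p-v)\,\tau(v-v')\,\tau(v'-p').
\]
Here $p$ and $p'$ range over the nodes of $T^-$ and $T^+$, including $w$. By (\ref{conv}), the terms with $(p,p')\ne(w,w)$ are $O(N^{6-d})$. The remaining term is the tail of a convergent series, and is small for large $L$.

Suppose instead that both points lie in $B(w,L)$ and that $\mathcal A^K_w$ holds. Then either a cluster of $\cL$ joins $B(w,L)$ to the complement of $B(w,K)$, or one of $T^\pm$ visits $B(w,L)$ outside its stopped initial part. By the boundedness of the clusters, (a) and (c), these events have vanishing probability when $N\to\infty$ and then $K\to\infty$. This proves (\ref{loc}).

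Next, put $Y'=(\Lambda(x_0)+\zeta)^{-1/2}$. Then $Y\le Y'$, with equality with probability tending to $1$, and $Y'$ is uniformly integrable. The variable $\Lambda(x_0)+\zeta$ converges in law to $g(0,0)$ times a chi-square variable with three degrees of freedom, so that $E[Y']\to\theta$. For large $N$, the variable $Y'$ and the events $\mathcal A^K_w$ are independent, because they involve different branches and disjoint sets of loops. Finally, for two infinite paths, the events $\mathcal A_w^K$ decrease to $\mathcal D_w$. Using (b) and (\ref{loc}), we get
\[
E[Y;T\text{ admissible}]\longrightarrow\theta\prod_w\frac{(n_{w^-}\otimes n_{w^+}\otimes P)[\mathcal D_w]}{|n_{w^-}|\,|n_{w^+}|}.
\]
Multiply this by the masses (\ref{mass}) and by the factor $2$ attached to each leaf in (\ref{tree}). Each of $x_1,\dots,x_n$ contributes $2(2\pi g(0,0))^{-1/2}=\theta$. Each branch point contributes $\lambda$, once we sum over the two assignments of sides and the $d$ directions of its edge, and integrate along this edge. The remaining Riemann sum gives the formula in Theorem \ref{high}.

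\subsection{The vertex factor is positive}
The masses $|n_{w^\pm}|$ are bounded, so $\lambda<\infty$. To prove that $\lambda>0$, fix $w$ in the edge $(0,e_1)$ and a large integer $K$. Let $S^\pm$ be the straight segment from $w$ (excluded) to $\pm Ke_1$, together with stubs of length $1/4$ on the other edges at its vertices. The paths from $w^\pm$ that reach $\pm Ke_1$ without leaving $S^\pm$ have positive mass. Under $n_{w^\pm}$, they continue as Brownian motions $W^\pm$ from $\pm Ke_1$, restricted to avoid $w$. It is therefore enough to show that the following two events occur together with positive probability, for independent $W^-$, $W^+$ and $\cL^w$.
\begin{itemize}
\item The paths $W^\pm$ avoid $w$, and none of the pairs $(W^-,W^+)$, $(W^-,S^+)$, $(S^-,W^+)$ is joined, directly or by a cluster of $\cL^w$. By a union bound and (\ref{conv}), this fails with probability $O(K^{6-d})$, which is less than $1$ for large $K$.
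\item No cluster of $\cL^w$ meets both $S^-$ and $S^+$. This has positive probability. Indeed, it occurs if $\Lambda^w$ has a zero on each of the finitely many edges that carry a stub of $S^-$, at a distance between $1/4$ and $1/2$ from the base of the stub.
\end{itemize}
Given $W^\pm$, both events are decreasing in the Poisson process $\cL^w$, and the second one does not depend on $W^\pm$. By the Harris--FKG inequality \cite[Theorem 20.4]{LP}, the probability of their intersection is at least the product of their probabilities. Hence $\lambda>0$, and Theorem \ref{high} is proved. \qed

\end{document}
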